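\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\diam}{\operatorname{diam}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}

\title[Sharp subelliptic estimates via a path inequality]{Sharp subelliptic estimates on special domains via a path inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Dall'Ara and Mongodi computed the sharp order of subellipticity of the $\dbar$-Neumann problem at the origin for a class of dilation-invariant domains $\{\im z_{n+1}>|F(z)|^2\}$. We give a short proof of their theorem. A partition of unity in the target of $F$ turns a bound on the diameters of the components of preimages of small balls into a subelliptic estimate. The same argument gives the order $1/(2\mu)$, conjectured by D'Angelo, for every holomorphic map $F$ of finite multiplicity $\mu$.
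\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Subelliptic estimates}
Let $\Omega$ be a pseudoconvex domain with smooth boundary near $q\in b\Omega$. The $\dbar$-Neumann problem satisfies a \emph{subelliptic estimate of order $s>0$} at $q$ if
\begin{equation}\label{eq:sub}
\|u\|_s^2\leq C\,Q(u),\qquad Q(u):=\|\dbar u\|^2+\|\dbar^*u\|^2+\|u\|^2,
\end{equation}
for all $(0,1)$-forms $u\in\mathrm{dom}(\dbar^*)$ that are smooth on $\overline\Omega$ and supported in a fixed neighborhood of $q$. Here $\|\cdot\|_s$ is the $L^2$-Sobolev norm of order $s$ on $\Omega$ and $\|\cdot\|=\|\cdot\|_0$. The supremum $s(\Omega,q)$ of these orders is the \emph{sharp order of subellipticity}. It depends only on the germ of $\Omega$ at $q$.

This paper is about the \emph{special domains} introduced by Kohn \cite{K},
\begin{equation}\label{eq:special}
\Omega_F=\{(z,z_{n+1})\colon\ \im z_{n+1}>|F(z)|^2\}\subset\C^{n+1},
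\end{equation}
where $F$ is a holomorphic map with values in $\C^m$ and $F(0)=0$.

\subsection{The sharp order. Earlier work}
Catlin bounded $s(\Omega,q)$ from above by means of analytic discs \cite{C83}, and from below by means of bounded plurisubharmonic weights with large Hessian \cite{C87}. For special domains, effective lower bounds were also obtained with Kohn's multipliers by Siu \cite{S} and Kim--Zaitsev \cite{KiZ}. These general lower bounds are far from sharp. Better weights are known for particular maps: see Cho \cite{Cho} for monomial maps, and Catlin--Cho \cite{CC} and Khanh--Zampieri \cite{KhZ} for triangular ones.

Dall'Ara and Mongodi \cite[Theorem 5.3]{DM} found the exact value of $s(\Omega_F,0)$ when $F:\C^n\to\C^n$ is homogeneous, vanishes only at $0$, and has corank at most one elsewhere. Their proof starts with a microlocal reduction to spectral gap estimates. It then foliates neighborhoods of the critical points by discs that follow approximate minimal eigenvectors of the Levi form. On each disc it applies a weighted $\dbar$-uncertainty principle, together with an inductive analysis of clusters of roots of polynomials.

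\subsection{Outline of the paper}
We reprove that result, restated as Theorem \ref{thm:main} below, without uncertainty principles, eigenvector fields or root clusters. By the criterion of Catlin and Cho, it suffices to add a bounded function to $|F|^2/\delta$ so that the Hessian becomes at least $c\delta^{-2s}$. Section \ref{sec:weights} states this criterion and includes a direct proof.

The new step is in Section \ref{sec:path}. The Hessian of a cutoff $\theta(F/\sqrt\delta)$ is bounded by a multiple of the Hessian of $|F|^2/\delta$, so we may localize to preimages of balls of size $\sqrt\delta$. If a connected component of such a preimage has diameter at most $\ell$ and contains the point $c$, then $|z-c|^2/\ell^2$ is bounded there and has Hessian $\ell^{-2}$. Thus only the diameters of the components matter, and these are controlled by the multiplicity of $F$. Patching local weights is Catlin's idea. What is different here is that the covering is chosen in the target of $F$, which removes the need for the adapted boxes and stability estimates of \cite{CC}.

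Section \ref{sec:main} deduces the theorem by scaling, and Section \ref{sec:closing} records two further consequences. Besides textbook results (the basic $L^2$ estimate, the preparation theorem and B\'ezout's theorem), we use only Catlin's necessary condition, which \cite{DM} also uses for sharpness.

\subsection{Notation}
For a smooth real function $f$ and a vector $v$, put
\[
\partial f(v)=\sum_j\frac{\partial f}{\partial z_j}v_j,\qquad
H_f(v)=\sum_{j,k}\frac{\partial^2f}{\partial z_j\partial\overline z_k}v_j\overline v_k .
\]
If $F$ is holomorphic with Jacobian matrix $F'$, then $H_{f\circ F}(v)=H_f(F'v)$. In particular $H_{|F|^2}(v)=|F'v|^2$. The \emph{multiplicity} of $F$ at $p$ is
\[
\mu_p(F)=\dim_\C\mathcal O_p/(F_1-F_1(p),\dots,F_m-F_m(p)),
\]
where $\mathcal O_p$ is the ring of holomorphic germs at $p$.

A \emph{nonsingular disc} is a holomorphic germ $\psi$ at $0\in\C$ with $\psi'(0)\neq0$. For any holomorphic germ $f$ at $0\in\C$ with values in a complex manifold, $\nu_0(f)$ is the order of vanishing of $f-f(0)$ in local coordinates. The Hermitian product $(\cdot,\cdot)$ is linear in the first entry. The constants implicit in $\lesssim$ do not depend on $\delta$, $k$ or the form being estimated.

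\section{Subellipticity via bounded weights}\label{sec:weights}

The following form of Catlin's criterion \cite[Theorem 2.2]{C87} is the Main Lemma of \cite{Cho}. A reader who accepts it can go on to Section \ref{sec:path}.

\begin{prp}[Weights imply subellipticity]\label{prp:criterion}
Let $B\subset\C^n$ be an open ball centered at $0$, let $\varphi$ be smooth and plurisubharmonic on $B$ with $\varphi(0)=0$, and let $0<s\leq\frac12$. Suppose there is $c>0$ such that, for each $\delta\in(0,1]$, some $g_\delta\in C^\infty(B)$ satisfies
\begin{equation}\label{eq:weight}
0\leq g_\delta\leq1,\qquad H_{\varphi/\delta+g_\delta}(v)\geq c\,\delta^{-2s}|v|^2\quad\text{on $B$, for all $v\in\C^n$}.
\end{equation}
Then $\Omega=\{\im z_{n+1}>\varphi(z)\}$ satisfies a subelliptic estimate of order $s$ at $0$.
\end{prp}

\begin{proof}
Write $z_{n+1}=t+iy$, $r=\varphi(z)-y$ and $S_\delta=\{-\delta<r<0\}$. Fix a compact neighborhood $K\subset B\times\R$ of the origin. Let $\mathcal D$ be the space of forms $u=\sum u_j\,d\overline z_j$ that are smooth on $\overline\Omega$, have all derivatives in $L^2$, vanish unless $(z,y)\in K$, and satisfy the boundary condition $\partial r(u)=0$ on $b\Omega$. We prove \eqref{eq:sub} on $\mathcal D$.

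The basic estimate on pseudoconvex domains \cite[Section 2]{BS} says that, for smooth $\beta\leq0$ and compactly supported $u\in\mathcal D$,
\begin{equation}\label{eq:basic}
\sum_{j,l}\Big\|\frac{\partial u_j}{\partial\overline z_l}\Big\|^2\leq Q(u),\qquad \int_\Omega e^\beta H_\beta(u)\leq Q(u).
\end{equation}
If $\beta$ does not depend on $t$, these extend to all $u\in\mathcal D$: multiply $u$ by a cutoff in $t/R$ and let $R\to\infty$.

\textbf{Step 1: the strip.} The function $\beta=e^{r/\delta+g_\delta}+e^{r/\delta}-4$ is plurisubharmonic and takes values in $[-4,0]$ on $\overline\Omega$. For $v=(v',v_{n+1})$, on the part of $S_\delta$ where $(z,y)\in K$, we have
\[
H_\beta(v)\geq e^{-1}\big(c\,\delta^{-2s}|v'|^2+\delta^{-2}|\partial r(v)|^2\big)\gtrsim\delta^{-2s}|v|^2,
\]
because $|\partial r/\partial z_{n+1}|=\frac12$. Hence \eqref{eq:basic} gives
\begin{equation}\label{eq:strip}
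\|u\|_{L^2(S_\delta)}^2\lesssim\delta^{2s}Q(u)\qquad(u\in\mathcal D).
\end{equation}

\textbf{Step 2: one band of frequencies.} For $k\geq0$, let $P_k$ be the Fourier projection in the variable $t$ onto $\{2^k\leq1+|\xi|<2^{k+1}\}$. Since $r$ does not depend on $t$, $P_k$ preserves $\mathcal D$ and $\sum_kQ(P_ku)=Q(u)$. Put $f=P_ku$ and $\delta=2^{-k}$. We claim that
\begin{equation}\label{eq:band}
\|f\|^2\lesssim\delta^{2s}Q(f),\qquad \|f\|_1^2\lesssim\delta^{2s-2}Q(f).
\end{equation}

Let $\chi$ be smooth, equal to $0$ on $(-\infty,\frac12]$ and to $1$ on $[1,\infty)$. The form $\tilde f=\chi(-r/\delta)f$ extends smoothly by zero, and its $t$-frequencies lie in the same band. Plancherel's theorem in $(t,y)$ and \eqref{eq:basic} give
\[
\delta^{-1}\|\tilde f\|\leq\|\tilde f\|+\|\partial_t\tilde f\|
\leq\|\tilde f\|+2\Big\|\frac{\partial\tilde f}{\partial\overline z_{n+1}}\Big\|
\lesssim Q(f)^{1/2}+\delta^{-1}\|f\|_{L^2(S_\delta)}.
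\]
As $f=\tilde f$ on $\Omega\setminus S_\delta$, the first claim follows from \eqref{eq:strip}.

Next, $\|\partial_tf\|\leq2\delta^{-1}\|f\|$. So $\partial_tf$ obeys the second bound in \eqref{eq:band}. By \eqref{eq:basic}, so do all the $\partial f/\partial\overline z_j$, and therefore also $\partial_yf=i\partial_tf-2i\,\partial f/\partial\overline z_{n+1}$. Now use the coordinates $(z,t,x)$ with $x=-r$, in which $\Omega$ is $\{x>0\}$. We have $\partial_x=\partial_y$, and for $j\leq n$ the new $\partial/\partial\overline z_j$ differs from the old one by a bounded multiple of $\partial_y$. In these coordinates $\|\partial f/\partial z_j\|=\|\partial f/\partial\overline z_j\|$, by integration by parts in $z$. This proves the second claim.

\textbf{Step 3: summation.} Let $E$ extend each coefficient evenly in $x$. It commutes with $P_k$, and is bounded on $L^2$ and on $W^1$. The pieces $EP_ku$ are orthogonal in $W^s(\R^{2n+2})$. By H\"older's inequality on the Fourier side and \eqref{eq:band},
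\[
\|u\|_s^2\lesssim\sum_k\|EP_ku\|_{W^s}^2
\lesssim\sum_k\|P_ku\|^{2(1-s)}\|P_ku\|_1^{2s}
\lesssim\sum_kQ(P_ku)=Q(u).\qedhere
\]
\end{proof}

\section{A path inequality for holomorphic maps}\label{sec:path}

\begin{dfn}[Path inequality]
A map $F$ satisfies the \emph{path inequality with exponent $\sigma\geq1$} on a set $U\subseteq\C^n$ if there is $C>0$ such that
\begin{equation}\label{eq:path}
|\gamma(1)-\gamma(0)|^\sigma\leq C\diam F(\gamma)
\end{equation}
for every continuous $\gamma:[0,1]\to U$. Here $F(\gamma)$ stands for $F(\gamma([0,1]))$.
\end{dfn}

We show that this inequality implies subellipticity, and then that it holds near every point of finite multiplicity.

\subsection{From paths to weights}

\begin{prp}[The path inequality implies subellipticity]\label{prp:path}
Let $B\subset\C^n$ be an open ball centered at $0$, and let $F:B\to\C^m$ be holomorphic with $F(0)=0$. If $F$ satisfies the path inequality with exponent $\sigma$ on $B$, then $\Omega_F$ satisfies a subelliptic estimate of order $1/(2\sigma)$ at $0$.
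\end{prp}

\begin{proof}
Fix a smooth partition of unity on $\C^m$ consisting of the lattice translates of one nonnegative function, supported in an open ball of diameter $1$. Dilate it by $\rho=\sqrt\delta$. We get a partition of unity $\{\theta_a\}$, with $\theta_a$ compactly supported in an open ball $D_a$ of diameter $\rho$, and
\[
\sum_a|\partial\theta_a(\eta)|\leq M\frac{|\eta|}{\rho},\qquad
\sum_a|H_{\theta_a}(\eta)|\leq M\frac{|\eta|^2}{\rho^2}\qquad(\eta\in\C^m),
\]
where $M\geq1$ depends only on $m$.

The connected components of $F^{-1}(D_a)$ are open and path connected. By \eqref{eq:path}, each has diameter at most $\ell=(C\rho)^{1/\sigma}$. Choose one point in each component, and let $c_a(z)$ be the point chosen in the component of $z$. Since $c_a$ is locally constant, the function $h_a(z)=|z-c_a(z)|^2/\ell^2$ is smooth on $F^{-1}(D_a)$, and
\[
0\leq h_a\leq1,\qquad|\partial h_a(v)|\leq\frac{|v|}{\ell},\qquad H_{h_a}(v)=\frac{|v|^2}{\ell^2}.
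\]
Define
\[
g=\sum_a(\theta_a\circ F)\,h_a .
\]
Each term extends smoothly by zero to $B$, the sum is locally finite, and $0\leq g\leq1$. Put $X=|v|/\ell$ and $Y=|F'v|/\rho$. The product rule gives
\begin{align*}
H_g(v)&=\sum_a\Big((\theta_a\circ F)\,H_{h_a}(v)+2\re\big(\partial\theta_a(F'v)\,\overline{\partial h_a(v)}\big)+h_a\,H_{\theta_a}(F'v)\Big)\\
&\geq X^2-2MXY-MY^2\ \geq\ \tfrac12X^2-3M^2Y^2 .
\end{align*}
But $Y^2=H_{|F|^2/\delta}(v)$. Hence $g_\delta=g/(3M^2)$ satisfies
\[
H_{|F|^2/\delta+g_\delta}(v)\geq\frac{X^2}{6M^2}=\frac{\delta^{-1/\sigma}|v|^2}{6M^2C^{2/\sigma}}.
\]
This is \eqref{eq:weight} with $2s=1/\sigma$, and Proposition \ref{prp:criterion} applies.
\end{proof}

\subsection{From multiplicity to paths}
We use the Weierstrass preparation theorem in the following standard form (see \cite[Chapter III]{M} or \cite[\S4]{AGV}). If $F:(\C^n,0)\to(\C^m,0)$ is holomorphic and $e_1,\dots,e_\mu\in\mathcal O_0$ span $\mathcal O_0/(F_1,\dots,F_m)$ over $\C$, then every germ in $\mathcal O_0$ can be written as $\sum_i(a_i\circ F)e_i$, with $a_i$ holomorphic near $0\in\C^m$.

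\begin{lem}[Local path inequality]\label{lem:local}
If $\mu=\mu_p(F)$ is finite, then $F$ satisfies the path inequality with exponent $\mu$ on a neighborhood of $p$.
\end{lem}

\begin{proof}
We may assume $p=0$ and $F(0)=0$. Take $e_1,\dots,e_\mu$ as above with $e_1=1$, and form the column vector $e=(e_i)$. Fix $j\leq n$. Applying the preparation theorem to each $z_je_i$, we get
\[
z_j\,e(z)=A(F(z))\,e(z)
\]
near $0$, for a holomorphic $\mu\times\mu$ matrix $A$. Put $P(w,\zeta)=\det(\zeta I-A(w))$. Since $e(z)\neq0$, we have $P(F(z),z_j)=0$. As $P$ is Lipschitz near the origin, for $z$ and $z^0$ in a small ball around $0$,
\[
|P(F(z^0),z_j)|=|P(F(z^0),z_j)-P(F(z),z_j)|\leq C|F(z^0)-F(z)|.
\]

Let $\gamma$ be a path in that ball, and set $z^0=\gamma(0)$ and $\rho=\diam F(\gamma)$. The monic polynomial $P(F(z^0),\cdot)$ has degree $\mu$, and its modulus is at most $C\rho$ along the $j$-th coordinate $\gamma_j$ of $\gamma$. So $\gamma_j$ stays in the union of the $\mu$ closed discs of radius $(C\rho)^{1/\mu}$ centered at the roots. Projecting onto a real line through $\gamma_j(0)$ and $\gamma_j(1)$, we cover the segment between these points by $\mu$ intervals of length $2(C\rho)^{1/\mu}$. Thus
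\[
|\gamma_j(1)-\gamma_j(0)|\leq2\mu(C\rho)^{1/\mu}.
\]
Summing over $j$ proves the lemma.
\end{proof}

\section{The sharp order on dilation-invariant special domains}\label{sec:main}

In this section, the components of $F:\C^n\to\C^n$ are homogeneous polynomials of degree $d\geq1$, and $F^{-1}(0)=\{0\}$. The functions $|F|^2$ obtained in this way form the class $\mathcal H_{n,d}$ of \cite{DM}. Let $\pi:\C^n\setminus\{0\}\to\PP^{n-1}$ be the projection, and let $\widetilde F$ be the self-map of $\PP^{n-1}$ with $\widetilde F\circ\pi=\pi\circ F$. Two invariants from \cite{DM} enter the statement.

\begin{dfn}[Order of flatness]
$\mathfrak t(\widetilde F)$ is the supremum of $\nu_0(\widetilde F\circ\widetilde\psi)$ over nonsingular discs $\widetilde\psi$ in $\PP^{n-1}$. For $n=1$ we set it equal to $0$.
\end{dfn}

\begin{dfn}[Catlin's type]
For $q\in b\Omega$, consider families of holomorphic maps $\Psi_\lambda:\{|\zeta|<\lambda\}\to\C^{n+1}$, $0<\lambda\leq1$, such that
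\[
\lim_{\lambda\to0}\Psi_\lambda(0)=q,\qquad\sup_\lambda\|\Psi_\lambda'\|_\infty<\infty,\qquad\inf_\lambda|\Psi_\lambda'(0)|>0.
\]
The type $T^1(b\Omega,q)$ is the supremum of the real numbers $k$ for which some such family satisfies $\sup_\zeta\operatorname{dist}(\Psi_\lambda(\zeta),b\Omega)=O(\lambda^k)$. Its upper semicontinuous envelope is
\[
\widetilde T^1(b\Omega,q)=\lim_{\epsilon\to0}\ \sup_{|q'-q|<\epsilon}T^1(b\Omega,q').
\]
\end{dfn}

\begin{thm}[Dall'Ara--Mongodi]\label{thm:main}
Assume that the Levi form of $|F|^2$ has a kernel of dimension at most one at every $p\neq0$, that is,
\begin{equation}\label{eq:corank}
\dim\ker F'(p)\leq1\qquad(p\neq0).
\end{equation}
Put $\tau=\max\{d,\mathfrak t(\widetilde F)\}$. Then $\Omega_F$ satisfies a subelliptic estimate of order $1/(2\tau)$ at the origin, and none of higher order. Moreover $\widetilde T^1(b\Omega_F,0)=2\tau$, so that $s(\Omega_F,0)=1/\widetilde T^1(b\Omega_F,0)$.
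\end{thm}

\subsection{Reduction to a key lemma}
We recall Catlin's necessary condition.

\begin{thm}[Catlin {\cite[Theorem 3]{C83}}]\label{thm:catlin}
If $\Omega$ is pseudoconvex with smooth boundary and a subelliptic estimate of order $s$ holds at $q\in b\Omega$, then $T^1(b\Omega,q)\leq1/s$.
\end{thm}

An estimate at $q$ is also an estimate at all nearby boundary points. Hence $\widetilde T^1(b\Omega,q)\leq1/s(\Omega,q)$.

Since $|F(z)|$ is comparable to $|z|^d$, the fibers of $F$ are compact analytic sets, and so are finite. By B\'ezout's theorem $\mu_p(F)\leq d^n$ for all $p$. Therefore
\[
\sigma:=\max\Big\{d,\ \max_{p\neq0}\mu_p(F)\Big\}
\]
is finite.

\begin{lem}[Key lemma]\label{lem:key}
With $F$, $\sigma$ and $\tau$ as above:
\begin{enumerate}
\item $F$ satisfies the path inequality with exponent $\sigma$ on the unit ball;
\item if \eqref{eq:corank} holds, then $\sigma\leq\tau$;
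\item $2\tau\leq\widetilde T^1(b\Omega_F,0)$.
\end{enumerate}
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By (1) and Proposition \ref{prp:path}, a subelliptic estimate of order $1/(2\sigma)$ holds at the origin. With (3), Theorem \ref{thm:catlin} and (2), this gives
\[
2\tau\leq\widetilde T^1(b\Omega_F,0)\leq\frac1{s(\Omega_F,0)}\leq2\sigma\leq2\tau .
\]
All these numbers are therefore equal. In particular the order $1/(2\tau)=1/(2\sigma)$ is attained, and it is the best possible.
\end{proof}

It remains to prove the three parts of the lemma.

\subsection{Scaling: proof of (1)}
By Lemma \ref{lem:local} and compactness of the unit sphere, there are $\epsilon\in(0,\frac12]$ and $C$ such that \eqref{eq:path} holds, with exponent $\sigma$, on every closed ball of radius $\epsilon$ centered on the sphere. We may raise the local exponents to $\sigma$ because these balls have diameter at most $1$.

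Let $\gamma$ be a path in the unit ball with distinct endpoints. Reversing it if necessary, assume that $R:=|\gamma(0)|\geq|\gamma(1)|$. The path $\gamma/R$ starts on the unit sphere, and its endpoints are at distance $L=|\gamma(1)-\gamma(0)|/R\leq2$. Stop it when its distance from the starting point first equals $\epsilon L/2$, which is at most $\min\{\epsilon,L\}$. Applying \eqref{eq:path} to the stopped path, we get
\[
(\epsilon L/2)^\sigma\leq C\diam F(\gamma/R)=CR^{-d}\diam F(\gamma).
\]
Thus
\[
|\gamma(1)-\gamma(0)|^\sigma\leq C(2/\epsilon)^\sigma R^{\sigma-d}\diam F(\gamma),
\]
and $R^{\sigma-d}\leq1$ because $R\leq1$ and $\sigma\geq d$. \qed

\subsection{Multiplicity in corank one: proof of (2)}
Let $p\neq0$. By \eqref{eq:corank}, after reordering the components, $F_1,\dots,F_{n-1}$ have independent differentials at $p$. The equations $F_j=F_j(p)$, $j<n$, then define a smooth curve through $p$. Parametrize it by a nonsingular disc $\psi$ with $\psi(0)=p$. Composition with $\psi$ identifies $\mathcal O_p/(F_j-F_j(p):j<n)$ with $\C\{\zeta\}$, so
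\[
\mu_p(F)=\nu_0(F_n\circ\psi)=\nu_0(F\circ\psi).
\]
If $\mu_p(F)=1$, then $\mu_p(F)\leq d$. Otherwise $F'(p)\psi'(0)=0$, whereas Euler's identity gives $F'(p)p=d\cdot F(p)\neq0$. Hence $\psi'(0)\notin\C p$, which means that $\pi\circ\psi$ is nonsingular. It follows that
\[
\mu_p(F)=\nu_0(F\circ\psi)\leq\nu_0(\pi\circ F\circ\psi)=\nu_0(\widetilde F\circ\pi\circ\psi)\leq\mathfrak t(\widetilde F).
\]
In both cases $\mu_p(F)\leq\tau$. \qed

\subsection{Discs tangent to the boundary: proof of (3)}
Let $\psi$ be a nonsingular disc in $\C^n$, with $\psi(0)=p$ and $\nu_0(F\circ\psi)\geq k$. The nonsingular disc
\[
\Psi(\zeta)=\Big(\psi(\zeta),\ 2i\big(F(\psi(\zeta)),F(p)\big)-i|F(p)|^2\Big)
\]
passes through $q=(p,i|F(p)|^2)\in b\Omega_F$. For $r=|F|^2-\im z_{n+1}$, it satisfies
\[
\operatorname{dist}(\Psi(\zeta),b\Omega_F)\leq|r(\Psi(\zeta))|=|F(\psi(\zeta))-F(p)|^2=O(|\zeta|^{2k}).
\]
After a linear change of the parameter, the restrictions of $\Psi$ to $\{|\zeta|<\lambda\}$ show that $T^1(b\Omega_F,q)\geq2k$. By homogeneity we may replace $\psi$ by $\epsilon\psi$ and let $\epsilon\to0$. Therefore $\widetilde T^1(b\Omega_F,0)\geq2k$.

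A line through the origin gives $k=d$. To reach $\mathfrak t(\widetilde F)$, we lift discs as in \cite[Proposition 5.5]{DM}. Let $\widetilde\psi$ be a nonsingular disc in $\PP^{n-1}$ and let $\psi_0$ be any holomorphic lift to $\C^n\setminus\{0\}$. Choose $j$ with $F_j(\psi_0(0))\neq0$, and put $\psi=(F_j\circ\psi_0)^{-1/d}\psi_0$ for a local branch of the root. This disc is nonsingular, since $\pi\circ\psi=\widetilde\psi$. We have $F_j\circ\psi\equiv1$, so the other components of $F\circ\psi$ are affine coordinates of $\widetilde F\circ\widetilde\psi$. Hence $\nu_0(F\circ\psi)=\nu_0(\widetilde F\circ\widetilde\psi)$. Taking the supremum over $\widetilde\psi$ proves (3). \qed

\section{Closing remarks}\label{sec:closing}

Hypothesis \eqref{eq:corank} was used only in part (2) of Lemma \ref{lem:key}. For every $F$ as in Section \ref{sec:main}, in any dimension, we still have
\[
2\max\{d,\mathfrak t(\widetilde F)\}\leq\frac1{s(\Omega_F,0)}\leq2\max\Big\{d,\ \max_{p\neq0}\mu_p(F)\Big\}.
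\]

Section \ref{sec:path} uses neither homogeneity nor a rank condition. Combining Lemma \ref{lem:local} at $p=0$ with Proposition \ref{prp:path} gives the following.

\begin{cor}[Multiplicity bound]
If $F:(\C^n,0)\to(\C^m,0)$ is holomorphic and $\mu=\mu_0(F)$ is finite, then $\Omega_F$ satisfies a subelliptic estimate of order $1/(2\mu)$ at the origin.
\end{cor}

This is D'Angelo's conjecture \cite{DA} for special domains, in the form stated in \cite[Section 1]{CC}. Catlin and Cho prove it for triangular maps, and show that the order is sharp for $F=(z_1^{m_1},z_2^{m_2}-z_1,\dots,z_n^{m_n}-z_{n-1})$. We are not aware of an earlier proof for general $F$.

\end{document}
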